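\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Open problem}
\numberwithin{equation}{section}
\newcommand{\la}{\lambda}
\newcommand{\N}{\mathbb Z_{\geqslant0}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\br}[2]{\langle#1;#2\rangle}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title[Littlewood identities, hook formulas and elliptic functions]
{Bounded Littlewood identities, hook formulas and elliptic Macdonald functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate $(q,t)$-weighted sums over plane partitions on heaps by reflecting
one colour at a time. For finite simply-laced root systems this gives a bounded
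Littlewood identity and a tableau formula for the Macdonald polynomial indexed
by any multiple of a minuscule weight, including types $\mathrm E_6$ and
$\mathrm E_7$. For Dynkin diagrams that are arbitrary trees it proves Okada's
conjectured $(q,t)$-hook formula for all $d$-complete posets. In affine type
$\mathrm A$ it proves Shiraishi's main conjecture at the level of formal power
series: the normalised non-stationary Ruijsenaars function has a stationary
limit, and this limit diagonalises the elliptic Ruijsenaars operators.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Littlewood identities and plane partitions}
Macdonald's proof of MacMahon's conjecture on symmetric plane partitions
\cite{Mac95} rests on a bounded Littlewood identity, which expands a rectangular
orthogonal character in Schur functions. Proctor \cite{Pr84} placed product
formulas of MacMahon's kind in a family indexed by minuscule weights. Rains and
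Warnaar \cite{RW} lifted the bounded identities to Macdonald polynomials, and
derived formulas for affine characters from the Hall--Littlewood case. Their
proofs use the Cauchy identity for Koornwinder polynomials. They are therefore
confined to classical root systems, and they reach affine characters only
at $q=0$.

In this paper we start from the plane partitions instead. The resulting method
applies to exceptional, indefinite and affine root systems. For $n\in\Z$, let
\[
\varphi_n(a):=\frac{(ta;q)_n}{(qa;q)_n},\qquad
F(z):=\frac{(tz;q)_\infty}{(z;q)_\infty}=\sum_{n\geqslant0}\varphi_n(1)z^n,
\]
where $(a;q)_n=(a;q)_\infty/(aq^n;q)_\infty$.

Let $\Gamma$ be a forest, viewed as the Dynkin diagram of a Kac--Moody root
system with simple roots $\alpha_i$ and simple reflections $r_i$. Let $\omega$
be a sum of fundamental weights, at most one from each component. Choose
vertices $i_1,\dots,i_\ell$ such that the weights $\mu^0=\omega$ and
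$\mu^l=\mu^{l-1}-\alpha_{i_l}$ satisfy $(\mu^{l-1},\alpha_{i_l})=1$ for all
$l$. The \emph{heap} $H$ of $\mu=\mu^\ell$ consists of an uncoloured
\emph{frozen bead} $\hat1$, followed by one bead of colour $i_l$ for each $l$.
Two beads are \emph{adjacent} if their colours are adjacent in $\Gamma$, and
$\hat1$ is adjacent to the beads whose colour occurs in $\omega$. Placing each
bead below the earlier beads adjacent to it generates a partial order. This
order depends only on $\mu$, and it is graded by a depth $\abs b$ with
$\abs{\hat1}=0$. When $\Gamma$ ranges over trees, the posets
$H\setminus\{\hat1\}$ are precisely the connected $d$-complete posets
\cite{Pr99,St}.

A \emph{plane partition} on $H$ is an order-reversing map $\sigma:H\to\N$ with
$\sigma(\hat1)=0$. Write $c(b)$ for the colour of $b$ and put
$[\sigma]:=\sum_b\sigma(b)\alpha_{c(b)}$. Following Okada \cite{Ok}, define
\[
\wt(\sigma):=
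\frac{\prod_{b<b'\text{ adjacent}}
\varphi_{\sigma(b)-\sigma(b')}\big(t^{(\abs b-\abs{b'}-1)/2}\big)}
{\prod_{b<b',\,c(b)=c(b')}
\varphi_{\sigma(b)-\sigma(b')}\big(t^{(\abs b-\abs{b'})/2}\big)\,
\varphi_{\sigma(b)-\sigma(b')}\big(t^{(\abs b-\abs{b'})/2-1}\big)}.
\]
For $q=t$ this weight is $1$.

Our first result concerns an irreducible finite simply-laced root system $R$
with a minuscule weight $\omega_j$. Let $L$ be the Levi subsystem obtained by
deleting the vertex $j$. Denote the Macdonald polynomials \cite{Mac00} of $R$
and $L$ by $P_\la$ and $P^L_\la$. Let $H$ be the heap of $-\omega_j$, and let
$b_1>\dots>b_n$ be its beads of colour $j$, so that $b_n$ is its least bead. Put
\[
K_a:=\{b:\ b\leqslant b_a,\ b\not\leqslant b_{a+1}\},\qquad
\gamma_a:=\sum_{b\in K_a}\alpha_{c(b)},\qquad
h_a:=\tfrac12\big(\abs{b_n}-\abs{b_a}\big),
\]
where $K_n=\{b_n\}$. For $0\leqslant\nu_1\leqslant\dots\leqslant\nu_n$, let
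$\sigma_\nu$ be equal to $\nu_a$ on $K_a$ and to $0$ elsewhere.

\begin{theorem}[Bounded Littlewood identity]\label{T1}
For $m$ a nonnegative integer,
\begin{align}
P_{m\omega_j}&=\sum_{\sigma(b_n)\leqslant m}\wt(\sigma)
\prod_{a=1}^n\frac{\varphi_{m-\sigma(b_a)}(t^{h_a})}{\varphi_m(t^{h_a})}\,
e^{m\omega_j-[\sigma]}\label{E1}\\
&=\sum_{0\leqslant\nu_1\leqslant\dots\leqslant\nu_n\leqslant m}\wt(\sigma_\nu)
\prod_{a=1}^n\frac{\varphi_{m-\nu_a}(t^{h_a})}{\varphi_m(t^{h_a})}\,
P^L_{m\omega_j-\sum_a\nu_a\gamma_a}.\label{E2}
\end{align}
\end{theorem}

In type $\mathrm A$ this follows from \cite[Chapter VI]{Mac95}. For the spin
weights of type $\mathrm D$, \eqref{E2} is \cite[Theorem 4.3]{RW}, and a
tableau formula for the vector weight is proved in \cite{FHNSS}. The
exceptional cases appear to be new. They are $\mathrm E_6\supset\mathrm D_5$,
with $h=(3,0)$, and $\mathrm E_7\supset\mathrm E_6$, with $h=(8,4,0)$. By the
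evaluation formula \cite{Cher}, the sum in \eqref{E1} with
$e^{m\omega_j-[\sigma]}$ replaced by $t^{\sum_b\sigma(b)}$ equals
\[
\prod_{(\alpha,\omega_j)=1}\frac{(t^{\hgt\alpha+1};q)_m}{(t^{\hgt\alpha};q)_m}.
\]
This is a $(q,t)$-analogue of Proctor's formula.

Without the bound, the sum factorises for every heap.

\begin{theorem}[Okada's conjecture]\label{T2}
Let $H$ be any heap, and put
$\beta_l:=r_{i_\ell}\cdots r_{i_{l+1}}\alpha_{i_l}$. Then
\[
\sum_\sigma\wt(\sigma)\,e^{-[\sigma]}=\prod_{l=1}^\ell F(e^{-\beta_l}).
\]
\end{theorem}

The $e^{-\beta_l}$ are the hook monomials of the $d$-complete poset \cite{NO}.
Okada \cite{Ok} conjectured this formula and proved it for shapes, shifted
shapes and rooted trees. Ishikawa \cite{Is} added the birds and banners.
Product formulas for the same kind of sum, viewed as vertex functions of quiver
varieties, are proved in \cite{DS} for type $\mathrm A$ and in \cite{DJ} for
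type $\mathrm D$.

The third result is affine. Fix $N\geqslant2$, and extend $x_1,\dots,x_N$ and
$s_1,\dots,s_N$ to all integer indices by $x_{i+N}=px_i$ and
$s_{i+N}=\kappa s_i$. Consider the arrays $d=(d^{(i)}_j)_{j\leqslant i}$ such
that $d^{(i+N)}_{j+N}=d^{(i)}_j$ and each
$(d^{(j)}_j,d^{(j+1)}_j,\dots)$ is a partition. Define
\begin{equation}\label{Ef}
f:=\sum_d\prod_{i=1}^N\Big(\frac{qx_{i+1}}{tx_i}\Big)^{\sum_jd^{(i)}_j}\,
\frac{\prod_{j\leqslant i,\,l\leqslant i+1}
\varphi_{d^{(i)}_j-d^{(i+1)}_l}(s_l/s_j)}
{\prod_{j,l\leqslant i}\varphi_{d^{(i)}_j-d^{(i)}_l}(s_l/s_j)}.
\end{equation}
For $l\ll0$, the four factors that involve $l$ and a given nonzero entry cancel.
They are omitted, which makes the product finite. Up to $t\mapsto q/t$ and a
rescaling of the variables, $f$ is Shiraishi's non-stationary Ruijsenaars
function \cite{Sh,LNS1}. It is a $(q,t)$-deformation of the characters of
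$\widehat{\mathfrak{gl}}_N$, and a power series in the ratios $x_{i+1}/x_i$.
Let $f_0$ be the part of $f$ that involves only powers of $p$. With
$\theta(a;p)=(a;p)_\infty(p/a;p)_\infty$, the elliptic Ruijsenaars operators
\cite{Ru} are
\[
D_l:=\sum_{\substack{I\subset\{1,\dots,N\}\\\abs I=l}}\ 
\prod_{i\in I,\,j\notin I}\frac{\theta(tx_i/x_j;p)}{\theta(x_i/x_j;p)}
\prod_{i\in I}T_{q,x_i}.
\]

\begin{theorem}[Shiraishi's conjecture]\label{T3}
Every coefficient of $f/f_0$ is regular at $\kappa=1$. Let $f^{\rm st}$ be the
value of $f/f_0$ at $\kappa=1$, and write $s_i=q^{\la_i}t^{N-i}$. Then
\[
D_l\,x^\la f^{\rm st}=E_l(p)\,x^\la f^{\rm st}\qquad(1\leqslant l\leqslant N),
\]
where $E_l(p)$ is a power series in $p$ that does not depend on $x$.
\end{theorem}

For $l=1$ this is the formal content of the main conjecture of \cite{Sh}, which
was anticipated in gauge theory \cite{BKK}. The case $p=0$ is known from
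\cite{NS,BFS}. Eigenfunctions for small $p$ were constructed in \cite{LNS2} by
perturbation theory, without a closed formula. We do not address the
convergence of $f$, nor the duality conjectures of \cite{Sh}.

\subsection{Outline}
Section~\ref{S2} describes the part of a sum that belongs to a single colour.
In Section~\ref{S3} we transform that part with an identity of Langer,
Schlosser and Warnaar \cite{LSW}. This step is a weighted form of the toggles
in Pak's proof of the hook formula \cite{Pak}. In Section~\ref{S4} we show that
for $t=q^k$ the full sums are quasi-invariant, and that this property
determines them. The idea of characterising Macdonald eigenfunctions in this
way is due to Chalykh \cite{Ch}. An elliptic version of his characterisation is
sought in \cite{MMPZ}. The three theorems are proved in Section~\ref{S5}, and
Section~\ref{S6} lists some open problems.

\section{Heaps}\label{S2}

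\subsection{The beads of one colour}

\begin{lemma}\label{Lloc}
Let $H$ be the heap of $\mu$, and let $i$ be a colour with
$\abs{(\mu,\alpha_i)}\leqslant1$. Fix an order-reversing map $\sigma$ on the
beads that are not of colour $i$. The beads adjacent to colour $i$ can be
distributed so that each bead $b$ of colour $i$ receives an upper neighbour
$b^+$ of depth $\abs b-1$ and a lower neighbour $b^-$ of depth $\abs b+1$, with
two exceptions.
\begin{enumerate}
\item If $(\mu,\alpha_i)=-1$, the least bead of colour $i$ has no lower
neighbour.
\item If $(\mu,\alpha_i)=1$, one adjacent bead is left over. It is the upper
neighbour of the additional bead in the heap of $r_i\mu$.
\end{enumerate}
The extensions of $\sigma$ to a plane partition are given by the independent
conditions $\sigma(b^+)\leqslant\sigma(b)\leqslant\sigma(b^-)$.
\end{lemma}

\begin{proof}
Among $\hat1$ and the first $l$ coloured beads, the number adjacent to colour
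$i$ exceeds twice the number of colour $i$ by $(\mu^l,\alpha_i)$. Hence one
adjacent bead precedes the first bead of colour $i$, two lie between
consecutive ones, and $1+(\mu,\alpha_i)$ follow the last.

Covers occur only between adjacent beads. So if $b>b'$ are consecutive of
colour $i$, then $b$ covers one of the two beads between them, and $b'$ is
covered by one of them. If $\abs{b'}=\abs b+2$, both have the middle depth, and
we take for $b^-$ the one with the smaller value. Otherwise they have depths
$\abs b+1$ and $\abs{b'}-1$. The first then lies above the second, and we take
it for $b^-$. In both cases the remaining bead is $(b')^+$, and the stated
inequalities imply those of all covers involving colour $i$. For (2), apply
this to the heap of $r_i\mu$.
\end{proof}

\subsection{Arrangements}
Put $\br na:=(q/t)^{n/2}\varphi_n(t^{-1/2}a)$. Then
$\br na=\br{-n}{1/a}$.

An \emph{arrangement} is a family of heaps $H_a$ over the same $\Gamma$,
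together with parameters $w_a$. A bead $b\in H_a$ has \emph{base point}
$y_b:=w_at^{\abs b/2}$. Adjacency is determined by colours as before, also
between beads of different heaps. For $\sigma$ a plane partition on each heap,
let
\[
C(\sigma):=\frac{\prod_{\{b,b'\}\text{ adjacent}}
\br{\sigma(b)-\sigma(b')}{y_b/y_{b'}}}
{\prod_{b\neq b',\,c(b)=c(b')}\br{\sigma(b)-\sigma(b')}{t^{1/2}y_b/y_{b'}}},
\]
where the lower product is over ordered pairs. For a single heap, the count in
the proof of Lemma~\ref{Lloc} gives
\begin{equation}\label{ECwt}
C(\sigma)=(q/t)^{-(\mu,[\sigma])/2}\wt(\sigma).
\end{equation}

The summand of \eqref{Ef} has the same form. The heaps are the infinite chains
$\{(i,j):i\geqslant j\}$ for $j\in\Z$. The bead $(i,j)$ has colour $i$, base
point $t^{-i/2}/s_j$, value $d^{(i)}_j$, upper neighbour $(i+1,j)$ and lower
neighbour $(i-1,j)$. Products are taken over one period, and
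$e^{-\alpha_i}=x_{i+1}/x_i$. Then $f=\sum_\sigma C(\sigma)e^{-[\sigma]}$.

\section{An exchange identity}\label{S3}

For $u=(u_1,\dots,u_n)$ and $v=(v_1,\dots,v_n)$, let
\[
S(u,v;z):=\sum_{\theta\in\N^n}z^{\abs\theta}\prod_{a,b=1}^n
\frac{\br{\theta_a}{t^{1/2}u_a/u_b}\,\br{\theta_a}{t^{1/2}u_a/v_b}}
{\br{\theta_a-\theta_b}{t^{1/2}u_a/u_b}}.
\]
The following transformation is from \cite{LSW}; see also \cite{HLNR}. We
include a derivation to fix the normalisation.

\begin{proposition}\label{PLSW}
We have $S(u,v;z)=S(1/v,1/u;z)$.
\end{proposition}

\begin{proof}
The branching coefficient of the ordinary Macdonald polynomials is
\cite[Section VI.6]{Mac95}
\[
\psi_{\la/\nu}=\prod_{i\leqslant j}
\frac{\varphi_{\la_i-\nu_j}(t^{j-i})\,\varphi_{\nu_i-\la_{j+1}}(t^{j-i})}
{\varphi_{\nu_i-\nu_j}(t^{j-i})\,\varphi_{\la_i-\la_{j+1}}(t^{j-i})}.
\]
Fix $K$. Take integers $\la_1>\mu_1>\dots>\la_n>\mu_n>0$ whose gaps all exceed
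$K$. Let $\la=(\la_1,\dots,\la_n,\mu_n)$ and $\mu=(\mu_1,\dots,\mu_{n-1})$, and
set $u_a=q^{\mu_a}t^{-a-1/2}$ and $v_a=q^{\la_a}t^{1/2-a}$. We have
\[
P_{\la/\mu}(x,y)=\sum_{\mu_a\leqslant\nu_a\leqslant\la_a}
\psi_{\la/\nu}\psi_{\nu/\mu}\,x^{\abs{\nu/\mu}}y^{\abs{\la/\nu}}.
\]
Substituting $\nu_a=\mu_a+\theta_a$ shows that $P_{\la/\mu}(z,1)$, divided by
its lowest term, equals $S(u,v;z)$ up to order $z^K$. Substituting
$\nu_a=\la_a-\theta_a$ shows the same for $P_{\la/\mu}(1,z)$ and
$S(1/v,1/u;z)$. Since $P_{\la/\mu}$ is symmetric, the two coefficients of $z^K$
agree. They are rational in $(u,v)$, and the points considered are Zariski
dense.
\end{proof}

From here to the end of Section~\ref{S4}, let $0<q<1$ and $t=q^k$, where
$k\geqslant3$ is odd. All parameters are positive reals. Put
\[
\varpi(a):=a^{-(k-1)/2}(q^{1-k/2}a;q)_{k-1}=\varpi(1/a),\qquad
\Delta(z):=\prod_{\abs j<k}(z^{-1/2}-q^jz^{1/2})=-\Delta(1/z).
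\]
Then $\br na=\varpi(aq^n)/\varpi(a)$. So $C(\sigma)$ is a function of the
\emph{positions} $y_bq^{\sigma(b)}$, divided by the value of that function at
the base points. The factors that involve a given colour form
\[
\Omega(X;Y):=\prod_a\prod_{y\in Y}\varpi(X_a/y)\Big/
\prod_{a\neq b}\varpi(t^{1/2}X_a/X_b),
\]
where $X$ lists the positions of the beads of that colour, and $Y$ those of the
adjacent beads. For lists $u$ and $v$ of lengths $n$ and $n'$, cancellation
gives
\begin{equation}\label{Eext}
\frac{\Omega(t^{1/2}u;u\cup v)}{\varpi(t^{1/2})^n}
=\frac{\Omega(t^{-1/2}v;u\cup v)}{\varpi(t^{1/2})^{n'}}
=\prod_{a,b}\varpi(t^{1/2}u_a/v_b).
\end{equation}

Now fix $u_1,\dots,u_n$ and $M\in\N^n$. Put $v_a=tq^{M_a}u_a$,
$Y=\{u_a,v_a\}_{a\leqslant n}$ and $X_\theta=(t^{1/2}q^{\theta_a}u_a)_a$. With
$\theta$ ranging over the box $0\leqslant\theta_a\leqslant M_a$, define
\begin{align*}
B(Y';z)&:=\sum_\theta\Omega(X_\theta;Y\cup Y')\,z^{\abs\theta},\\
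A(u,Y';z)&:=\sum_\theta\sum_{l\geqslant0}
\Omega\big(X_\theta,t^{1/2}q^lu;\,Y\cup\{u\}\cup Y'\big)\,z^{\abs\theta+l},
\end{align*}
where $u$, and below also $v$, now denote single further parameters.

\begin{corollary}\label{Cex}
For generic $u_1,\dots,u_n,u,v$ the following hold.
\begin{enumerate}
\item $B(\emptyset;z)=z^{\abs M}B(\emptyset;1/z)$.
\item $A(u,\emptyset;z)=\varpi(t^{1/2})\,F\big(z\sqrt{q/t}\,\big)\,
z^{\abs M}B(u;1/z)$.
\item Define $g$ by $q^g=q^{\abs M}v/(tu)$. Then
$\Phi_{u,v}(z):=z^{-g/2}\Delta(z)A(u,v;z)$ is a finite sum, and
\[
\Phi_{u,v}(1/z)=\Phi_{v,u}(z),\qquad
\Phi_{u,v}(q^j)=\Phi_{u,v}(q^{-j})\quad(0<j<k).
\]
\end{enumerate}
\end{corollary}

\begin{proof}
In Proposition~\ref{PLSW}, set $v_a=tq^{M_a}u_a$ for $a\leqslant n$. This
restricts $\theta_a$ to the box on both sides. Then set $t=q^k$, and reverse
the box on the right. By \eqref{Eext}, the case of $n$ variables gives (1), and
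the case of $n+1$ variables gives
\begin{equation}\label{Edown}
A(u,v;z)=\sum_\theta\sum_{l\geqslant0}
\Omega\big(X_\theta,t^{-1/2}q^{-l}v;\,Y\cup\{u,v\}\big)\,
z^{\abs M-\abs\theta+l}.
\end{equation}

For (2), divide both sides of \eqref{Edown} by their constant terms and let
$v\to\infty$, using $\varpi(a)\sim a^{-(k-1)/2}$ as $a\to0$. Write
$\zeta=zq^{-(k-1)/2}$. The left side becomes a multiple of
$A(u,\emptyset;\zeta)$. On the right the sum over $l$ separates and gives
$\sum_l\varphi_l(1)(qz/t)^l=F(\zeta\sqrt{q/t})$, while the sum over $\theta$
becomes a multiple of $\zeta^{\abs M}B(u;1/\zeta)$. The constant follows from
\eqref{Eext}.

For (3), consider the rational function
\[
G(Z):=\sum_\theta\Omega\big(X_\theta,\,Z/\textstyle\prod X_\theta;\,
Y\cup\{u,v\}\big),
\]
where $\prod X_\theta$ is the product of the entries of $X_\theta$. Let
$Z_0=t^{(n+1)/2}u\prod_au_a$ and $\Pi=uv\prod_au_av_a$, so that
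$q^g=\Pi/Z_0^2$. For $K\geqslant\abs M$, the coefficient of $z^K$ in
$A(u,v;z)$ is $G(Z_0q^K)$. By \eqref{Edown} it is also $G(\Pi/(Z_0q^K))$. Hence
$G(Z)=G(\Pi/Z)$.

The possible poles of $G$ in $\mathbb C^*$ do not depend on $u$ or $v$, whereas
$\Pi$ does. So there are none. Counting degrees at $0$ and $\infty$ gives
\[
G(Z)=\sum_{\abs j<k}G_jZ^j,\qquad G_{-j}=\Pi^jG_j.
\]
Thus $A(u,v;z)$ is a polynomial plus $\sum_jG_jZ_0^j/(1-q^jz)$. It follows that
$\Phi_{u,v}$ is a finite sum, and that $z^{-g/2}A(u,v;z)\,dz/z$ has equal
residues at $q^j$ and $q^{-j}$. Since $z\Delta'(z)$ is invariant under
$z\mapsto1/z$, this gives $\Phi_{u,v}(q^j)=\Phi_{u,v}(q^{-j})$.

Finally, extend the sum defining $A(v,u;z)$ to all $l\in\Z$. The result is
$\sum_{K\in\Z}G(Z_0q^Kv/u)z^K$, which is annihilated by $\Delta(z)$. The terms
with $-k<l<0$ vanish. By \eqref{Edown}, the terms with $l\leqslant-k$ add up to
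$z^{\abs M-k}A(u,v;1/z)$. Therefore
\[
\Delta(z)A(v,u;z)=z^{\abs M-k}\Delta(1/z)A(u,v;1/z).
\]
The exponents $g$ attached to $(u,v)$ and $(v,u)$ have sum $2(\abs M-k)$, so
this is the identity $\Phi_{v,u}(z)=\Phi_{u,v}(1/z)$.
\end{proof}

By Lemma~\ref{Lloc}, the sums over one colour that we meet below have the form
$A$ or $B$. Here $u_a$ and $v_a$ are the positions of $b^+$ and $b^-$, and
$M_a=\sigma(b^-)-\sigma(b^+)$. These parameters need not be generic, because
several beads may lie in one heap. For two such beads, however, every factor
$\varpi$ has an argument $q^x$ with $\abs x\geqslant k/2$, and so is nonzero.
Corollary~\ref{Cex} therefore specialises term by term.

\section{Quasi-invariants}\label{S4}

We treat two kinds of arrangement together.
\begin{itemize}
\item[(F)] The root system is finite and simply laced. The $H_a$ are the heaps
of weights $\mu_a$ such that $\sum_a\mu_a=0$ and
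$\abs{(\mu_a,\alpha)}\leqslant1$ for all roots $\alpha$. Each root is
orthogonal to all the $\mu_a$, or to all but two. The $w_a$ are generic.
\item[(A)] The root system is $\mathrm A^{(1)}_{N-1}$, with null root $\delta$
and $e^{-\delta}=p$. The arrangement is that of \eqref{Ef}, with generic $s$
and $\kappa$.
\end{itemize}
Roots are always real roots, $W$ is the Weyl group, and $Q\supset Q_+$ are the
root lattice and its positive cone. In case (F), let $R_0$ be the set of roots
orthogonal to all $\mu_a$. In case (A), let $R_0=\emptyset$. Put
$m_\alpha=2k-1$ for $\alpha\in R_0$, and $m_\alpha=k-1$ otherwise.

Define a weight $\la$ by
\begin{equation}\label{Ela}
q^{(\la,\alpha_i)}=\prod_{b\text{ adjacent to colour }i}y_b\Big/
\prod_{c(b)=i}y_b^2,
\end{equation}
where each bead is cancelled against its two neighbours. In case (A) the right
side is $s_i/(ts_{i+1})$. By genericity, $(\la,\alpha)\notin\Z$ for
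$\alpha\notin R_0$. Let
\[
\Psi:=e^\la\sum_\sigma C(\sigma)e^{-[\sigma]},\qquad
\Delta_R:=e^{(2k-1)\rho}\prod_{\alpha>0}\prod_{\abs j<k}(1-q^je^{-\alpha}),
\qquad\Phi:=\Delta_R\Psi.
\]
The leading exponent of $\Phi$ is $\xi:=\la+(2k-1)\rho$. For $w\in W$ put
\[
\xi_w:=\xi-\sum_{\alpha>0,\ w\alpha<0}m_\alpha\alpha.
\]
Call a formal sum $\Xi=\sum_{\nu\in\xi+Q}c_\nu e^\nu$ \emph{admissible} if it
has the following three properties.
\begin{itemize}
\item[(a)] If $c_\nu\neq0$, then $w(\xi_w-\nu)\in Q_+$ for all $w\in W$. In
particular, each string $\nu+\Z\alpha$ carries only finitely many terms.
\item[(b)] For each root $\alpha$, each $\alpha$-string and $0<j<k$, the sum
over the string of
$c_\nu\big(q^{j(\nu,\alpha)/2}-q^{-j(\nu,\alpha)/2}\big)$ is zero.
\item[(c)] $r_\alpha\Xi=-\Xi$ for all $\alpha\in R_0$.
\end{itemize}

\begin{proposition}\label{Padm}
The sum $\Phi$ is admissible.
\end{proposition}

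\begin{proof}
The Weyl group acts on arrangements. In case (F), $r_i$ replaces each $\mu_a$
by $r_i\mu_a$. In case (A), it interchanges $s_j$ and $s_{j+1}$ for
$j\equiv i\pmod N$. Let $\Phi'$ be the sum attached to the reflected
arrangement. Note that $\Delta_R/\Delta(e^{-\alpha_i})$ is $r_i$-invariant and
has finite $\alpha_i$-strings.

Fix the values of the beads not of colour $i$, and put $z=e^{-\alpha_i}$. By
\eqref{Ela}, the highest exponent in the corresponding part of $\Psi$ pairs
with $\alpha_i$ to give $\abs M$ if $\alpha_i\in R_0$, and $g$ otherwise.

If $\alpha_i\in R_0$, every bead of colour $i$ has two neighbours, and
Corollary~\ref{Cex}(1) gives $r_i\Psi=\Psi$. Hence $r_i\Phi=-\Phi$. Property
(b) holds for $\alpha_i$ because of the factor $\Delta(z)$.

If $\alpha_i\notin R_0$, exactly one bead of colour $i$ lacks a lower
neighbour, and exactly one adjacent bead is left over. The sum over colour $i$
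is then $A(u,v;z)$. The reflection removes the first of these beads and creates
a bead below the second. It does not affect the other colours. So the reflected
arrangement has the sum $A(v,u;z)$, and by \eqref{Ela} its weight is
$\la'=r_i(\la+k\rho)-k\rho$. Corollary~\ref{Cex}(3) gives (b) for $\alpha_i$,
and shows that $r_i\Phi$ is a nonzero constant times $\Phi'$. The constant is
the ratio of the two values of $\Omega$ at the base points, so it does not
depend on the values that were fixed.

In case (A), all but finitely many beads of colour $i$ have value $0$, as do
their neighbours, and we may discard these triples. By \eqref{Eext} the ratio
just mentioned is $\varpi(t^{1/2}u/v)/\varpi(t^{1/2}v/u)$ or its inverse, with
$u,v$ at their base points. It does not depend on how many triples are kept.

In every case $r_i$ maps the leading exponent of $\Phi'$ to
$\xi-m_{\alpha_i}\alpha_i$. By induction on the length of $w$, the sum $w\Phi$
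is a multiple of the sum attached to the $w$-image of the arrangement, and it
has leading exponent $w\xi_w$. This proves (a). Since every root is conjugate
to a simple root, it also proves (b) and (c).
\end{proof}

\begin{lemma}\label{Lset}
Let $\Sigma$ be a nonempty set of exponents satisfying {\rm(a)}. Suppose that
each $\alpha$-string that meets $\Sigma$ contains two points of $\Sigma$
differing by at least $m_\alpha\alpha$. Then $\Sigma$ contains $\xi$ in case
{\rm(F)}, and a point of $\xi-\N\delta$ in case {\rm(A)}.
\end{lemma}

\begin{proof}
For $\eta$ in the interior of the Tits cone, let
$\chi(\eta)=\max_{\nu\in\Sigma}(\nu,\eta)$. Let $\chi_0(\eta)=(\xi_w,\eta)$,
where $w\eta$ is dominant. By (a), $\chi$ is convex and piecewise linear on
segments, and $\chi\leqslant\chi_0$.

Join a generic dominant point $\eta_0$ to a generic point $\eta_1$ by a
segment. The function $\chi_0$ changes slope only on the walls $\alpha^\perp$,
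where its gradient jumps by $m_\alpha\alpha$. At a generic point of such a
wall, $\chi$ is attained on the whole intersection of $\Sigma$ with one
$\alpha$-string. So the gradient of $\chi$ jumps by at least $m_\alpha\alpha$.
Hence $\chi-\chi_0$ is convex along the segment.

Let $\xi-\beta\in\Sigma$ be the point at which $\chi(\eta_0)$ is attained. By
convexity,
\[
0\geqslant\chi(\eta_1)-\chi_0(\eta_1)\geqslant-(\beta,\eta_1).
\]
Thus $\beta$ is nonnegative on the Tits cone. This forces $\beta=0$ in case
(F), and $\beta\in\N\delta$ in case (A).
\end{proof}

\begin{corollary}\label{Cuniq}
Assume only that $(\la,\alpha)\notin\Z$ for $\alpha\notin R_0$. Let $\Xi_0$ be
admissible, with coefficient $1$ at $\xi$. Then every admissible sum equals
$E\,\Xi_0$, where $E$ is a constant in case {\rm(F)} and a power series in $p$
in case {\rm(A)}.
\end{corollary}

\begin{proof}
Let $\alpha\notin R_0$. For $k-1$ points $\nu$ of an $\alpha$-string, put
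$y_\nu=q^{(\nu,\alpha)/2}$. The matrix $(y_\nu^j-y_\nu^{-j})_{0<j<k}$ is
nonsingular, because the $y_\nu$ are distinct and no product $y_\nu y_{\nu'}$
equals $1$. So a nonzero solution of (b) has at least $k$ terms. For
$\alpha\in R_0$, properties (b) and (c) force a string to vanish at the $2k-1$
points $e^\alpha=q^j$, $\abs j<k$. Hence Lemma~\ref{Lset} applies to the
support of any nonzero admissible sum.

Given an admissible $\Xi$, choose $E$ so that $\Xi-E\,\Xi_0$ has no term at
$\xi$ in case (F), and none in $\xi-\N\delta$ in case (A). This difference is
admissible, so it is zero.
\end{proof}

Let $\pi$ run over the orbit of a minuscule coweight, and put
$T_\pi e^\nu=q^{(\pi,\nu)}e^\nu$. Define
\[
D(t):=\sum_\pi a_\pi(t)T_\pi,\qquad
a_\pi(t):=t^{(\pi,\rho)}\prod_{\alpha>0}
\frac{1-t^{-(\pi,\alpha)}e^{-\alpha}}{1-e^{-\alpha}}.
\]
In case (F) this is Macdonald's operator. In case (A) we let $\pi$ run over the
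vectors in $\{0,1\}^N$ with $l$ entries equal to $1$, and we assume that
$\kappa=1$. Then $(\la+k\rho,\delta)=0$. So on sums with exponents in $\la+Q$,
the term $a_\pi(t)T_\pi$ depends only on $\pi$ modulo $\delta$, and $W$
permutes the terms. Expanding the theta functions shows that $D(t)$ acts on the
series following $e^\la$ as a constant multiple of $x^{-\la}D_lx^\la$, in the
notation of Theorem~\ref{T3}. In both cases, cancellation of the factors
belonging to each root gives
\begin{equation}\label{Econj}
\Delta_R\,D(t)=D(q/t)\,\Delta_R.
\end{equation}

\begin{lemma}\label{Lop}
The operator $D':=D(q/t)$ preserves admissible sums.
\end{lemma}

\begin{proof}
We follow the argument of \cite{Ch}. View $e^\nu$ as the function
$\eta\mapsto q^{(\nu,\eta)}$. Then (b) says, string by string, that
$\Xi(\eta)=\Xi(r_\alpha\eta)$ whenever $(\alpha,\eta)=j$ and $\abs j<k$.

Take $\alpha=\alpha_i$, and write $a_\pi=a_\pi(q/t)$. We have
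$r_ia_\pi=a_{r_i\pi}$. The only factor of $a_\pi$ with infinite
$\alpha$-strings is the one belonging to $\alpha$. Its simple pole at
$(\alpha,\eta)=0$ cancels between the terms $\pi$ and $r_i\pi$ of $D'\Xi$, by
the case $j=1$ of (b). So $D'\Xi$ has finite $\alpha$-strings, and
$r_iD'\Xi=D'r_i\Xi$. Moreover,
\[
(D'\Xi)(\eta)-(D'\Xi)(r_i\eta)
=\sum_\pi a_\pi(\eta)\big(\Xi(\eta+\pi)-\Xi(r_i(\eta+\pi))\big).
\]
Let $(\alpha,\eta)=j$ with $0<j<k$. Each difference on the right vanishes
unless $j=k-1$ and $(\pi,\alpha)=1$. In that case $a_\pi(\eta)=0$. So $D'\Xi$
satisfies (b) for $\alpha_i$.

The same argument applies to each $w\Xi$, which satisfies (b) and is supported
in $w\xi_w-Q_+$. By induction $wD'\Xi=D'w\Xi$ for all $w$. Since $D'$ preserves
the support $w\xi_w-Q_+$, properties (a), (b) and (c) follow.
\end{proof}

\section{Proofs of Theorems~\ref{T1}--\ref{T3}}\label{S5}

Each identity below is, coefficient by coefficient, an identity between
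rational functions. It therefore suffices to prove it for $t=q^k$ with $k$
large and odd.

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $G_H=\sum_\sigma C(\sigma)e^{-[\sigma]}$. Let $H'$ be obtained from $H$ by
removing the last bead, which has colour $i=i_\ell$. Fix the values off colour
$i$. By Lemma~\ref{Lloc}, the sums over colour $i$ in $H$ and $H'$ are
$A(u,\emptyset;z)$ and $B(u;z)$, with $z=e^{-\alpha_i}$. By \eqref{Eext}, the
factor $\varpi(t^{1/2})$ in Corollary~\ref{Cex}(2) is the ratio of their values
of $\Omega$ at the base points.

That identity replaces $\theta$ by $M-\theta$. On the total value $\Sigma_i$ of
colour $i$ in $H'$, this has the effect
$\Sigma_i\mapsto\sum_{j\sim i}\Sigma_j-\Sigma_i$, which is the action of $r_i$
on $[\sigma]$. Hence
\[
G_H=F\big(\sqrt{q/t}\,e^{-\alpha_i}\big)\,r_iG_{H'}.
\]
By induction, $G_H=\prod_lF(\sqrt{q/t}\,e^{-\beta_l})$. Now replace each
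$e^{-\beta}$ by $(q/t)^{(\mu,\beta)/2}e^{-\beta}$. Since
$(\mu,\beta_l)=(\mu^l,\alpha_{i_l})=-1$, the theorem follows from \eqref{ECwt}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Let $t=q^k$ and fix generic $s_1,\dots,s_N$. Divide $\Phi$ by the power series
in $p$ formed by its coefficients at $\xi-\N\delta$, and call the result
$\hat\Phi$. It is admissible for generic $\kappa$, and its coefficients are
rational in $\kappa$.

Let $\Sigma$ be the set of exponents whose coefficient has a pole at
$\kappa=1$. In a string that meets $\Sigma$, the leading Laurent coefficients
of the poles of highest order satisfy the equations (b) at $\kappa=1$. There we
still have $(\la,\alpha)\notin\Z$ for every real root $\alpha$. As in the proof
of Corollary~\ref{Cuniq}, the string therefore contains at least $k$ points of
$\Sigma$. But $\Sigma$ does not meet $\xi-\N\delta$, so it is empty by
Lemma~\ref{Lset}.

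Hence $\hat\Phi$ has an admissible limit $\Phi^{\rm st}$ at $\kappa=1$, with
leading coefficient $1$. The series $e^{-\la}\hat\Phi/\Delta_R$ has constant
term $1$, and it differs from $f$ by a factor depending only on $p$. So $f/f_0$
is regular at $\kappa=1$. A pole for generic $t$ would persist at $t=q^k$ for
all but finitely many $k$, and this proves the first claim.

By Lemma~\ref{Lop} and Corollary~\ref{Cuniq}, $\Phi^{\rm st}$ is an
eigenfunction of $D(q/t)$, with an eigenvalue that is a power series in $p$. By
\eqref{Econj}, $x^\la f^{\rm st}$ is an eigenfunction of $D_l$. Its eigenvalue
is the part of $x^{-\la}D_lx^\la f^{\rm st}$ that involves only powers of $p$.
This has rational coefficients, so the equation extends to all $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
In case (F), Proposition~\ref{Padm}, Lemma~\ref{Lop}, Corollary~\ref{Cuniq} and
\eqref{Econj} show that $\Psi$ is an eigenfunction of every operator $D(t)$.
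This extends to generic $q$, $t$ and $w_a$. If a root system has no component
$\mathrm E_8$, then $P_\la$ is the only $W$-invariant Laurent polynomial with
leading term $e^\la$ that is an eigenfunction of all the $D(t)$
\cite[Section 5]{Mac00}. We apply this twice.

\emph{Proof of \eqref{E1}.}
Take the arrangement of type (F) with $\mu_1=-\omega_j$ and $\mu_2=\omega_j$.
Its second heap consists of a frozen bead adjacent to colour $j$. Specialise
$w_1=1$ and $w_2=q^mt^{(\abs{b_n}+1)/2}$, so that $\la=m\omega_j$ by
\eqref{Ela}. This frozen bead contributes
\[
\prod_a(q/t)^{-\sigma(b_a)/2}\,
\frac{\varphi_{m-\sigma(b_a)}(t^{h_a})}{\varphi_m(t^{h_a})},
\]
which vanishes when $\sigma(b_n)>m$. By \eqref{ECwt}, $\Psi$ becomes the right
side of \eqref{E1}. The frozen bead now acts as a lower neighbour of $b_n$ with
value $m$, so every coloured bead has two neighbours. By
Corollary~\ref{Cex}(1) the sum is $W$-invariant. It is therefore
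$P_{m\omega_j}$.

\emph{Proof of \eqref{E2}.}
It suffices to show that
\begin{equation}\label{ELevi}
\sum_{\sigma:\ \sigma(b_a)=\nu_a}\frac{\wt(\sigma)}{\wt(\sigma_\nu)}\,
e^{-[\sigma]}=P^L_{-\sum_a\nu_a\gamma_a}.
\end{equation}
The left side is a Laurent polynomial with the correct leading term. By
Corollary~\ref{Cex}(1) it is invariant under the Weyl group of $L$. We will
obtain it by specialising an arrangement of type (F) for $L$.

Let $K_0=H\setminus(K_1\cup\dots\cup K_n)$, and let $\eta_a$ be the weight of
the heap $K_0\cup\dots\cup K_a$. Thus $\eta_a=\eta_{a-1}-\gamma_a$ and
$\eta_n=-\omega_j$. For $a<n$, the only bead that can be added to this heap is
$b_{a+1}$. Hence $(\eta_a,\alpha_i)\leqslant0$ for $i\neq j$.

Now add the beads of $K_a$ one at a time, starting with $b_a$. Suppose that the
roots added so far have sum $\gamma$, and that the next bead has colour $i$.
Then $(\eta_{a-1}-\gamma,\alpha_i)=1$, so $(-\gamma,\alpha_i)\geqslant1$. By
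induction $\gamma$ is conjugate to $\alpha_j$ under the Weyl group of $L$, and
so $(-\gamma,\alpha_i)=1$. Therefore $K_a$ is a heap for $L$ with frozen bead
$b_a$, and $\gamma_a$ is a root with $(\gamma_a,\omega_j)=1$. The weights of
the $L$-heaps $K_0,K_1,\dots,K_n$ are the restrictions of
$\eta_0,-\gamma_1,\dots,-\gamma_n$. Their sum is zero.

We have $(\gamma_a,\gamma_b)\geqslant0$, because $\gamma_a+\gamma_b$ is not a
root. Since $\eta_{a-1}$ and $\eta_a$ have equal length, we also have
\[
1=(\eta_{a-1},\gamma_a)=(\eta_0,\gamma_a)-\sum_{b<a}(\gamma_b,\gamma_a).
\]
As $(\eta_0,\gamma_a)\leqslant1$, the $\gamma_a$ are mutually orthogonal and
$(\eta_0,\gamma_a)=1$. So $\eta_0-\sum_{a\in J}\gamma_a$ is conjugate to
$\eta_0$ for every subset $J$. This gives
$\sum_a\abs{(\gamma_a,\alpha)}\leqslant2$ for every root $\alpha$. A root of
$L$ therefore pairs nontrivially with at most three of the $n+1$ weights. These
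pairings are $\pm1$ and have sum zero, so there are none or two of them. The
arrangement is thus of type (F).

Put $w_0=1$ and $w_a=\varepsilon^aq^{\nu_a}t^{\abs{b_a}/2}$, and let
$\varepsilon\to1$. Write a term of $\Psi$ as $\sigma-\sigma_\nu$, where
$\sigma:H\to\N$ is order-reversing on each $K_a$. If $\sigma$ is a plane
partition on $H$, its weight tends to $\wt(\sigma)/\wt(\sigma_\nu)$, because
$\varphi_{l+l'}(a)=\varphi_l(a)\varphi_{l'}(aq^l)$. It remains to show that all
other terms tend to zero.

Call a pair $b<b'$ \emph{inverted} if $\sigma(b)<\sigma(b')$. An inverted pair
has its beads in different $K_a$. Each inverted cover gives a simple zero at
$\varepsilon=1$. Each inverted pair of equal colour whose depths differ by $2$
gives a simple pole. There are no other zeros or poles.

A pair of the second kind spans a diamond. Its two middle beads have different
colours, and each of its two sides contains an inverted cover. If there is such
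a pair, root the tree $\Gamma$ at its colour. To every such pair assign an
inverted cover on a side whose middle colour is a child of the colour of the
pair. A cover of this kind determines the pair, so the assignment is injective.
The pair at the root has two such sides, so one inverted cover is left over.
Hence there are more zeros than poles whenever some cover is inverted.

The left side of \eqref{ELevi} is therefore an eigenfunction of all the
operators $D(t)$ for $L$. This proves \eqref{ELevi}.
\end{proof}

\section{Open problems}\label{S6}

The identities of \cite{RW} for types $\mathrm B$ and $\mathrm C$ involve
special values of the second parameter $t_2$. They are not covered by
Theorem~\ref{T1}.

\begin{problem}
Find the analogue of Corollary~\ref{Cex} at a multiple edge of the Dynkin
diagram, and extend Theorems~\ref{T1} and \ref{T2} to root systems that are not
simply laced.
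\end{problem}

The proofs of Lemma~\ref{Lset} and Corollary~\ref{Cuniq} apply to every
simply-laced affine root system. Outside type $\mathrm A$, what is missing is
the existence of a nonzero admissible sum.

\begin{problem}
Construct admissible sums for the other affine root systems. In particular,
find the $(q,t)$-deformations of the affine character formulas of \cite{RW}
that arise in this way.
\end{problem}

\begin{thebibliography}{99}
\bibitem{BFS} A. Braverman, M. Finkelberg and J. Shiraishi, Macdonald
polynomials, Laumon spaces and perverse coherent sheaves, Contemp. Math. 610
(2014), 23--41.
\bibitem{BKK} M. Bullimore, H.-C. Kim and P. Koroteev, Defects and quantum
Seiberg--Witten geometry, J. High Energy Phys. 05 (2015), 095.
\bibitem{Ch} O. Chalykh, Macdonald polynomials and algebraic integrability,
Adv. Math. 166 (2002), 193--259.
\bibitem{Cher} I. Cherednik, Macdonald's evaluation conjectures and difference
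Fourier transform, Invent. Math. 122 (1995), 119--145.
\bibitem{DJ} H. Dinkins and J. Jang, Vertex functions of type D Nakajima quiver
varieties, preprint, 2025.
\bibitem{DS} H. Dinkins and A. Smirnov, Quasimaps to zero-dimensional
$A_\infty$-quiver varieties, Int. Math. Res. Not. (2022).
\bibitem{FHNSS} B. Feigin, A. Hoshino, M. Noumi, J. Shibahara and J. Shiraishi,
Tableau formulas for one-row Macdonald polynomials of types $C_n$ and $D_n$,
SIGMA 11 (2015), 100.
\bibitem{HLNR} M. Halln\"as, E. Langmann, M. Noumi and H. Rosengren, From
Kajihara's transformation formula to deformed Macdonald--Ruijsenaars and
Noumi--Sano operators, Selecta Math. 28 (2022).
\bibitem{Is} M. Ishikawa, $(q,t)$-hook formula for birds and banners, preprint,
2013.
\bibitem{LSW} R. Langer, M. J. Schlosser and S. O. Warnaar, Theta functions,
elliptic hypergeometric series, and Kawanaka's Macdonald polynomial conjecture,
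SIGMA 5 (2009), 055.
\bibitem{LNS1} E. Langmann, M. Noumi and J. Shiraishi, Basic properties of
non-stationary Ruijsenaars functions, SIGMA 16 (2020), 105.
\bibitem{LNS2} E. Langmann, M. Noumi and J. Shiraishi, Construction of
eigenfunctions for the elliptic Ruijsenaars difference operator, Comm. Math.
Phys. 391 (2022), 901--950.
\bibitem{Mac95} I. G. Macdonald, Symmetric Functions and Hall Polynomials,
second edition, Oxford University Press, 1995.
\bibitem{Mac00} I. G. Macdonald, Orthogonal polynomials associated with root
systems, S\'em. Lothar. Combin. 45 (2000), B45a.
\bibitem{MMPZ} A. Mironov, A. Morozov, A. Popolitov and Z. Zakirova, Elliptic
triad, preprint, 2024.
\bibitem{NO} H. Naruse and S. Okada, Skew hook formula for $d$-complete posets
via equivariant $K$-theory, Algebr. Comb. 2 (2019), 541--571.
\bibitem{NS} M. Noumi and J. Shiraishi, A direct approach to the bispectral
problem for the Ruijsenaars--Macdonald $q$-difference operators,
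arXiv:1206.5364.
\bibitem{Ok} S. Okada, $(q,t)$-deformations of multivariate hook product
formulae, J. Algebraic Combin. 32 (2010), 399--416.
\bibitem{Pak} I. Pak, Hook length formula and geometric combinatorics, S\'em.
Lothar. Combin. 46 (2001), B46f.
\bibitem{Pr84} R. A. Proctor, Bruhat lattices, plane partition generating
functions, and minuscule representations, European J. Combin. 5 (1984),
331--350.
\bibitem{Pr99} R. A. Proctor, Minuscule elements of Weyl groups, the numbers
game, and $d$-complete posets, J. Algebra 213 (1999), 272--303.
\bibitem{RW} E. M. Rains and S. O. Warnaar, Bounded Littlewood identities, Mem.
Amer. Math. Soc. 270 (2021), no. 1317.
\bibitem{Ru} S. N. M. Ruijsenaars, Complete integrability of relativistic
Calogero--Moser systems and elliptic function identities, Comm. Math. Phys. 110
(1987), 191--213.
\bibitem{Sh} J. Shiraishi, Affine screening operators, affine Laumon spaces and
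conjectures concerning non-stationary Ruijsenaars functions, J. Integrable
Syst. 4 (2019), xyz010.
\bibitem{St} J. R. Stembridge, Minuscule elements of Weyl groups, J. Algebra 235
(2001), 722--743.
\end{thebibliography}
\end{document}
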